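\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\tr}{\mathfrak t}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Triviality of three- and four-dimensional dynamical triangulations at large coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random triangulations of the three- and four-dimensional spheres with $N$ simplices and weight $e^\kappa$ per vertex, that is, Euclidean dynamical triangulations. We show that for every sufficiently large fixed $\kappa$ they are branched polymers: the susceptibility exponent is $1/2$, and the rescaled triangulation converges to the continuum random tree in the Gromov-Hausdorff-Prokhorov topology. For boundaries of simplicial polytopes the result is unconditional. For arbitrary triangulations it assumes only that the free energy is finite, which is also necessary. We show as well that there are no singular vertices. The proof combines a law of large numbers along bottlenecks with a structure theorem for spheres close to equality in the lower bound theorem.
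\end{abstract}

\tableofcontents

\section{Introduction}

Random planar maps give a well understood discretization of two-dimensional quantum gravity. Their analogues in dimensions three and four, the Euclidean dynamical triangulations, were introduced in the early 1990s \cite{ADJ91,AM92,AJ92}. They have been studied mostly by simulation; see \cite{ADJ97} for background.

The simulations show two phases. In the crumpled phase the diameter is very small, and a few \textbf{singular vertices} lie in a huge number of simplices. In the elongated phase the triangulation looks like a tree, or \textbf{branched polymer} \cite{AV92,AJ95}. This paper concerns the existence of the second phase.

Let $d\in\{3,4\}$. A \textbf{$d$-sphere} is a finite simplicial complex homeomorphic to $S^d$ whose vertex links are piecewise linear (PL) $(d-1)$-spheres. We view it up to isomorphism. It is \textbf{polytopal} if it is the boundary complex of a simplicial polytope in $\mathbb R^{d+1}$. Its $d$-dimensional faces are \textbf{facets}, and its $(d-1)$-dimensional faces are \textbf{ridges}. We write $|T|$, $f_0(T)$ and $f_1(T)$ for the numbers of facets, vertices and edges of $T$. When $d=4$, $|T|$ is even, and $N$ below is always taken even.

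\begin{definition}
Let $\cS$ be the class of all $d$-spheres or the class of polytopal $d$-spheres. For $\kappa\in\mathbb R$, the \textbf{dynamical triangulation} $T_N$ is the random member of $\cS$ with $N$ facets and law
\[
\P(T_N=T)=\frac1{Z_N}\,\frac{e^{\kappa f_0(T)}}{|\Aut T|},
\]
where $Z_N=Z_N(\kappa)$ is the normalizing constant.
\end{definition}

At fixed $N$, the number of $(d-2)$-dimensional faces is an increasing affine function of $f_0$. So this is the law given by the Einstein-Hilbert-Regge action, and $\kappa$ plays the role of the inverse Newton constant.

The model has a thermodynamic limit only if $Z_N$ grows at most exponentially. Since $f_0\le N+d$ and $|\Aut T|\le (d+1)!\,N$, this condition does not depend on $\kappa$. It is the \textbf{exponential bound}
\begin{equation}\label{eq:EB}
\#\{T\in\cS:|T|=N\}\le\Lambda^N\quad\text{for some }\Lambda<\infty\text{ and all }N.
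\end{equation}
Polytopal spheres are shellable, so they satisfy \eqref{eq:EB} by a theorem of Benedetti and Ziegler \cite{BZ11}, which extends work of Durhuus and Jonsson \cite{DJ95}. For the class of all spheres, \eqref{eq:EB} is the standing assumption of the physics literature and a well-known question of Gromov \cite{Gro00}.

The prediction of \cite{AV92,AJ95}, supported by the heuristic analysis in \cite{Gab98}, can be put as follows.

\begin{conjecture}\label{conj}
For all large enough $\kappa$, the triangulation $T_N$ is a branched polymer. That is, $Z_N\sim CN^{\gamma-3}e^{\mu N}$ with $\gamma=1/2$, and $T_N$ with distances divided by $\sqrt N$ converges to the continuum random tree.
\end{conjecture}

There are two natural ways to view $T_N$ as a metric-measure space. The first is the set of facets, with the dual graph distance $d^*$ and the uniform probability measure $\nu^*$. The second is the set of vertices, with the graph distance $d^\circ$ and the law $\nu^\circ$ of a uniform vertex of a uniform facet. The \textbf{continuum random tree} (CRT) is the measured real tree coded by a standard Brownian excursion \cite{Ald93}. Our main result proves Conjecture~\ref{conj} whenever the free energy is finite.

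\begin{theorem}\label{thm:main}
Let $d\in\{3,4\}$. Let $\cS$ be the class of polytopal $d$-spheres, or let it be the class of all $d$-spheres and assume \eqref{eq:EB}. There is $\kappa_0<\infty$ such that for each $\kappa\ge\kappa_0$ there are constants $C,a^*,a^\circ>0$ and $\mu\in\mathbb R$ for which, as $N\to\infty$:
\begin{enumerate}
\item $Z_N\sim CN^{-5/2}e^{\mu N}$.
\item The spaces $(T_N,a^*N^{-1/2}d^*,\nu^*)$ and $(T_N,a^\circ N^{-1/2}d^\circ,\nu^\circ)$ converge jointly in law to the same CRT, for the Gromov-Hausdorff-Prokhorov (GHP) distance.
\end{enumerate}
\end{theorem}

The same analysis rules out the singular vertices of the crumpled phase.

\begin{theorem}\label{thm:singular}
In the setting of Theorem~\ref{thm:main}, there is $C'=C'(\kappa)$ such that, with probability tending to $1$, every vertex of $T_N$ lies in at most $C'\log N$ facets.
\end{theorem}

\begin{remark}
We do not prove \eqref{eq:EB} for all spheres. Since part 1 of Theorem~\ref{thm:main} implies \eqref{eq:EB}, what we prove for that class is that Conjecture~\ref{conj} is \emph{equivalent} to the exponential bound. Our $\kappa_0$ is far from optimal, and we say nothing about the phase transition. For $d=4$ we do not prescribe the PL structure; this makes no difference if the smooth Poincar\'e conjecture holds.
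\end{remark}

\begin{remark}
To our knowledge, earlier rigorous results concern only the limit $\kappa=\infty$ and its analogues, where the triangulation is built from a tree by definition. See \cite{AM08} for stack triangulations, \cite{DJS} for $k$-trees and \cite{GR14} for melonic graphs. At finite $\kappa$, the sphere $T_N$ contains a positive density of pieces that are not of this kind, and there is no enumeration formula for these pieces.
\end{remark}

Our strategy comes from Feng's work \cite{Fen23} on Fortuin-Kasteleyn planar maps with $q>4$ (see \cite{OAI26} for the finite-volume version). Feng cuts the map at pinch points into independent bubbles. A finite-expectation bound and the law of large numbers then show that the graph metric is asymptotically a multiple of a tree metric. A related scheme was used for subcritical graph classes in \cite{PSW16}.

A triangulated sphere has no cut vertex, so we cut along empty simplices instead. Distances are then only approximately additive, which is a minor difficulty. The main difficulty is to show that the bubbles are small. It is not true that a large sphere with no empty simplex must pay a large energy. Theorem~\ref{thm:structure} shows that the only way to avoid paying is to consist of a few long ``necklaces'', and these have almost no entropy. That theorem holds for all $d$-spheres and does not use \eqref{eq:EB}. Its proof builds on Walkup's local retriangulations \cite{Wal70} and Kalai's rigidity method \cite{Kal87}. The closest earlier results we know are the classifications of spheres with $g_2=1$ \cite{NN11} and $g_2=2$ \cite{Zhe18}, and the finiteness theorem of Swartz \cite{Swa08}.

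The paper is organized as follows. Section~\ref{sec:prime} recalls the decomposition of a sphere into primes. Section~\ref{sec:few} proves the structure theorem and counts primes. In Section~\ref{sec:tree} we encode $T_N$ by a tree of bubbles that converges to the CRT. Section~\ref{sec:metric} compares the metrics of $T_N$ with the metric of this tree. The last section treats singular vertices.

\section{Prime decomposition}\label{sec:prime}

We identify faces with their vertex sets and put $D=d+1$, so a facet has $D$ vertices and a ridge has $d$. Let
\[
g(T)=f_1(T)-Df_0(T)+\binom{D+1}{2}.
\]
This number is usually called $g_2$. The Dehn-Sommerville relations read $|T|=f_1-f_0$ for $d=3$ and $|T|=2f_1-6f_0+12$ for $d=4$. In both cases,
\begin{equation}\label{eq:DS}
|T|-2=d\,(f_0(T)-D)+(d-2)\,g(T).
\end{equation}
So at fixed $N$, the weight $e^{\kappa f_0(T)}$ is proportional to $t^{g(T)}$, where $t=e^{-\kappa(d-2)/d}$.

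A \textbf{connected sum} $T_1\#T_2$ is formed by deleting one facet from each sphere and identifying their boundaries along any bijection of the vertices. Both $g(T)$ and $|T|-2$ are additive under this operation. A connected sum of copies of the simplex boundary $\partial\Delta^{d+1}$ is called \textbf{stacked}.

Place the vertices of a graph at generic points $p_x\in\mathbb R^D$. A \textbf{stress} is a real function $\omega$ on the edges such that $\sum_y\omega_{xy}(p_x-p_y)=0$ for every $x$. Whether a graph carries a nonzero stress depends only on its isomorphism class. It always does if it has $m\ge D$ vertices and more than $Dm-\binom{D+1}2$ edges.

\begin{theorem}[Lower bound theorem \cite{Wal70,Kal87}]\label{thm:LBT}
For every $d$-sphere $T$ with $d\in\{3,4\}$, the stresses of the graph of $T$ form a vector space of dimension $g(T)$. Moreover, $g(T)=0$ if and only if $T$ is stacked.
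\end{theorem}

\noindent\textbf{Missing facets.} A \textbf{missing facet} of $T$ is a set $F$ of $D$ vertices which is not a face, although all its proper subsets are. A sphere with no missing facet is \textbf{prime}. By Theorem~\ref{thm:LBT}, every prime other than $\partial\Delta^{d+1}$ has $g\ge1$. The following decomposition is standard.

\begin{lemma}\label{lem:decomp}
Every $d$-sphere $T$ is, in a unique way, a connected sum of primes arranged in a tree. The edges of this tree are the missing facets of $T$, and each of them is a facet of the two primes it joins. For every face $\varphi$ of $T$, the primes containing $\varphi$ form a subtree, whose edges are the missing facets containing $\varphi$. If $\varphi$ is a ridge, this subtree is a path.
\end{lemma}

\begin{proof}
Let $F$ be a missing facet. By the PL Schoenflies theorem in dimensions two and three, $\partial F$ cuts the link of each vertex of $F$ into two PL balls. So $\partial F$ is locally flat, and by Brown's generalized Schoenflies theorem it cuts $T$ into two balls. Capping each of them with $F$ writes $T=T_1\#T_2$.

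No edge joins the interiors of the two sides. Hence the missing facets of $T$ are $F$ together with those of $T_1$ and $T_2$. Induction gives everything except the last sentence. That sentence holds because a ridge lies in exactly two facets of each prime containing it.
\end{proof}

\noindent\textbf{Necklaces.} Let $\sigma$ be a set of $d$ vertices, and let $x_0,\dots,x_m$ be distinct vertices outside $\sigma$, with $m\ge1$. The \textbf{necklace} of length $m$ with \textbf{axis} $\sigma$ is the family
\[
\big\{(\sigma\setminus\{a\})\cup\{x_{i-1},x_i\}:\ a\in\sigma,\ 1\le i\le m\big\}.
\]
The vertices $x_1,\dots,x_{m-1}$ are its \textbf{beads}. For example, the join of $\partial\sigma$ with a cycle of length at least three is a prime sphere made of two necklaces. It has $g=1$ however long the cycle is.

Suppose the members of a necklace are facets of $T$. The link of a bead $x_i$ contains the $(d-1)$-sphere $\partial\sigma*\{x_{i-1},x_{i+1}\}$, where $x_{i-1}$ and $x_{i+1}$ are taken as two isolated points. So the link equals this sphere. Thus beads lie in no facet outside their necklace. If $m\ge2$ and $T$ is prime, then $\sigma$ is not a face, since otherwise $\sigma\cup\{x_1\}$ would be a missing facet.

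If $m\ge4$, we can \textbf{shorten} the necklace. Choose $2\le i\le m-2$, and replace the $2d$ facets containing $x_i$ by the $d$ facets $(\sigma\setminus\{a\})\cup\{x_{i-1},x_{i+1}\}$. The pair $x_{i-1}x_{i+1}$ was not an edge, so the result is a $d$-sphere. Up to isomorphism it does not depend on $i$, and $T$ is recovered by subdividing an edge between two beads.

\begin{lemma}\label{lem:closed}
Let $\cS$ be either of our two classes.
\begin{enumerate}
\item $T_1\#T_2\in\cS$ if and only if $T_1,T_2\in\cS$.
\item If $T\in\cS$ has a necklace of length $m>m_0:=2d+5$ whose axis is not a face, then the shortened sphere is in $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the polytopal case needs an argument. Connected sums of simplicial polytopes are polytopal \cite[Section 8.6]{Zie95}. Conversely, let $T=\partial Q$. The barycenter of any non-face of $T$ lies in the interior of $Q$. If $F$ is a missing facet, the section of $Q$ by the hyperplane through $F$ is therefore a $d$-polytope. Its boundary contains $\partial F$ and so equals $\partial F$. Thus the hyperplane cuts $Q$ into polytopes realizing the two summands.

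For part 2, put the vertices of $Q$ in general position. By Steinitz's theorem, the barycenter of $\sigma$ is interior to the convex hull of some set of at most $2D$ vertices. As $m-3>2D$, some $x_i$ with $2\le i\le m-2$ is outside this set. Let $Q'$ be the convex hull of all vertices except $x_i$.

A facet of $Q'$ is either a facet of $Q$ avoiding $x_i$, or a set of $D$ neighbors of $x_i$. It cannot contain $\sigma$, whose barycenter is interior to $Q'$. So every facet of $Q'$ is a facet of the shortened sphere. A $d$-sphere contains no other $d$-sphere as a subcomplex, so the two coincide.
\end{proof}

\section{Prime spheres are few}\label{sec:few}

For a family $\mathcal F$ of $D$-element sets, let $s(\mathcal F)$ be the least number of parts in a partition of $\mathcal F$ into necklaces and single sets. Write $s(T)$ when $\mathcal F$ is the family of facets of $T$. Deleting one member of a necklace leaves at most two necklaces and $d-1$ single sets. Hence
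\begin{equation}\label{eq:robust}
\text{deleting a set raises $s$ by at most $d$, and adding a set raises it by at most $1$.}
\end{equation}

\begin{theorem}\label{thm:structure}
There is a constant $C$ such that every prime $d$-sphere $T\ne\partial\Delta^{d+1}$, $d\in\{3,4\}$, satisfies $s(T)\le C\,g(T)$.
\end{theorem}

We argue by induction on $g$. The first lemma finds a vertex near which $T$ can be simplified.

\begin{lemma}\label{lem:vertex}
Let $T\ne\partial\Delta^{d+1}$ be prime, with $f_0(T)>4(4D+1)\,g(T)$. Then some vertex $u$ has degree $k\in[d+2,4D]$, and its link $L$ is an induced subcomplex of $T$.
\end{lemma}

\begin{proof}
Write $g=g(T)$. The average degree is less than $2D+2g/f_0<3D$. So at least a quarter of the vertices have degree at most $4D$. Among them we can greedily choose a set $I$ of more than $g$ pairwise non-adjacent vertices. For $u\in I$, let $G_u$ be the graph induced on $u$ and its neighbors.

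Suppose $G_u$ carries a nonzero stress. We claim that it carries one which is nonzero on an edge at $u$. Take a stress of minimal support $H$. If $H$ has no edge at $u$, replace one of the vertices of $H$ by $u$. Since $u$ is adjacent to all other vertices of $G_u$, this gives an isomorphic subgraph of $G_u$. It too is a minimal support of a stress, which proves the claim.

An edge at $u$ belongs to no $G_{u'}$ with $u'\in I\setminus\{u\}$. So the stresses obtained from different $u\in I$ are linearly independent. By Theorem~\ref{thm:LBT}, there is $u\in I$ for which $G_u$ has no nonzero stress. Let $k$ be its degree and $L$ its link. Then $G_u$ has at most $D(k+1)-\binom{D+1}2$ edges, so the neighbors of $u$ span at most $dk-\binom{d+1}2$ edges of $T$.

On the other hand, $L$ has at least $dk-\binom{d+1}2$ edges. This is Euler's formula if $d=3$, and Theorem~\ref{thm:LBT} for the $3$-sphere $L$ if $d=4$. Hence every edge of $T$ between neighbors of $u$ lies in $L$, and $L$ is stacked when $d=4$.

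If $k=d+1$, the neighbors of $u$ form either a missing facet or a facet. In the second case $T=\partial\Delta^{d+1}$. Both are excluded, so $k\ge d+2$. It follows that every minimal non-face of $L$ has $2$ or $d$ vertices. This is clear for a $2$-sphere, and for a stacked $3$-sphere it follows by induction on the number of summands.

We have seen that the minimal non-faces of size $2$ are not faces of $T$. If a minimal non-face $\sigma$ of size $d$ were a face of $T$, then $\sigma\cup\{u\}$ would be a missing facet. So no non-face of $L$ on the neighbors of $u$ is a face of $T$.
\end{proof}

\begin{lemma}\label{lem:move}
With $T$ and $u$ as in Lemma~\ref{lem:vertex}, the star of $u$ can be retriangulated using only the neighbors of $u$, so as to give a $d$-sphere $T'$ with $g(T')\le g(T)-1$.
\end{lemma}

\begin{proof}
The link $L$ has $k\ge d+2$ vertices and $dk-\binom{d+1}2>dk/2$ edges. So some vertex $v$ has degree $\ell\ge d+1$ in $L$. Deleting $v$ from $L$ leaves a PL ball. The cone over this ball with apex $v$ is a PL $d$-ball with boundary $L$. Its interior faces are not faces of $T$, because $L$ is induced. Substituting it for the star of $u$ therefore gives a $d$-sphere $T'$.

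We have removed one vertex and $k$ edges, and added $k-1-\ell$ edges. Thus $g(T')=g(T)-(\ell-d)$.
\end{proof}

The sphere $T'$ may have very many prime factors. The point of the next proof is that nearly all of them line up into necklaces.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Put $\tilde s=s+2d+1$. We show by induction on $g=g(T)\ge1$ that $\tilde s(T)\le Cg$. If $f_0(T)\le4(4D+1)g$, then \eqref{eq:DS} gives $\tilde s(T)\le|T|+2d+1\le C_0g$ for a constant $C_0$.

Otherwise take $T'$ from Lemma~\ref{lem:move}, and let $r=2^{4D}$. Passing from $T$ to $T'$ deletes at most $r$ facets, and creates at most $r$ facets and at most $r$ ridges. By \eqref{eq:robust},
\begin{equation}\label{eq:TT}
\tilde s(T)\le\tilde s(T')+Dr.
\end{equation}

Every missing facet $F$ of $T'$ contains a new ridge. Indeed, otherwise all proper subsets of $F$ are faces of $T$. As $T$ is prime, $F$ is then a facet of $T$. It avoids $u$, so it is a facet of $T'$, a contradiction. By Lemma~\ref{lem:decomp}, each new ridge $\rho$ determines a path $\pi_\rho$ in the tree of primes of $T'$. We have just shown that these paths cover all edges of the tree.

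Call a prime factor of $T'$ \emph{ordinary} if it is a copy of $\partial\Delta^{d+1}$, has degree two in the tree, and is not an endpoint of any $\pi_\rho$. Call it \emph{special} otherwise. The paths have at most $2r$ endpoints. Every leaf of the tree is one of them, so at most $2r$ nodes have degree three or more. Hence at most $4r$ special factors are copies of $\partial\Delta^{d+1}$. Let $P_1,\dots,P_q$ be the other special factors, where $q=0$ is allowed. Additivity gives $\sum_jg(P_j)=g(T')\le g-1$.

Consider a maximal chain $Q_1,\dots,Q_m$ of ordinary factors. Let $F_0,\dots,F_m$ be the missing facets along it, so that $F_{i-1}$ and $F_i$ are facets of $Q_i$. Choose a new ridge $\rho\subset F_0$. The path $\pi_\rho$ cannot end at any $Q_i$, so $\rho\subset F_i$ for all $i$. Write $F_i=\rho\cup\{x_i\}$, with distinct $x_i$. Then $Q_i$ is the boundary of the simplex $\rho\cup\{x_{i-1},x_i\}$. Its facets other than $F_{i-1}$ and $F_i$ are the sets $(\rho\setminus\{a\})\cup\{x_{i-1},x_i\}$ for $a\in\rho$. So the facets of $T'$ contributed by the chain form a single necklace.

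Let $p$ be the number of special factors. Replacing each chain by an edge leaves a tree on $p$ nodes. Thus there are at most $p-1$ chains, and the gluing deletes $2(p-1)$ facets from the special factors. By \eqref{eq:robust},
\[
s(T')\le\sum_{P\text{ special}}s(P)+(2d+1)(p-1),\qquad\text{that is,}\qquad
\tilde s(T')\le\sum_{P\text{ special}}\tilde s(P).
\]
Now $\tilde s(\partial\Delta^{d+1})\le3D$. By \eqref{eq:TT} and the induction hypothesis,
\[
\tilde s(T)\le\sum_{j=1}^q\tilde s(P_j)+13Dr\le C(g-1)+13Dr.
\]
The choice $C=\max(C_0,13Dr)$ completes the induction.
\end{proof}

From now on $\cS$ is as in Theorem~\ref{thm:main}. The next corollary is the only place where \eqref{eq:EB} is used.

\begin{corollary}\label{cor:count}
For each $z\in(0,1)$ there is $A=A(z)<\infty$ such that, for all $g\ge1$,
\[
\sum_{P\in\cS\text{ prime},\ g(P)=g}z^{|P|}\le A^g.
\]
\end{corollary}

\begin{proof}
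Partition the facets of $P$ into at most $Cg$ necklaces and single facets. Shorten each necklace until its length is at most $m_0$. The axes of the long necklaces are non-faces at the start. They remain non-faces, because every new face contains a bead of the necklace being shortened, and beads lie on no axis. By Lemma~\ref{lem:closed} we end with a sphere $P_0\in\cS$ having at most $C_1g$ facets, where $C_1=dm_0C$.

We recover $P$ from $P_0$ by subdividing one edge in each shortened necklace into a path. No two of these edges lie in a common facet. So $P$ is determined by $P_0$ together with the number of vertices inserted in each edge of $P_0$. The total number inserted is at most $|P|$, and $P_0$ has at most $10C_1g$ edges. Taking $\Lambda\ge2$ in \eqref{eq:EB}, the sum is at most $\Lambda^{C_1g+1}(1-z)^{-10C_1g}$.
\end{proof}

\section{Bubble tree converges to CRT}\label{sec:tree}

\subsection{Boltzmann triangulations}

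A sphere is \textbf{rooted} if one facet is distinguished and its vertices are ordered. An automorphism fixing an ordered facet is trivial, so $T$ has $D!\,|T|/|\Aut T|$ rooted versions. Rooting $T_N$ uniformly therefore gives a rooted sphere with $N$ facets and law proportional to $t^{g(T)}$.

Summing over rooted primes $P\in\cS$, put
\[
\Phi(z)=\sum_Pt^{g(P)}z^{|P|-1}.
\]
The simplex boundary contributes $z^{d+1}$. Choose $\kappa_0$ so that $tA(4/5)<1$ for all $\kappa\ge\kappa_0$, and fix such a $\kappa$. Corollary~\ref{cor:count} gives $\Phi(3/4)<\infty$, since the factor $D!\,|P|$ from rooting is absorbed in passing from $4/5$ to $3/4$.

We have $\Phi'(0)=0$, $\Phi'(z)\ge(d+1)z^d$ and $(d+1)^{-1/d}<3/4$. So there is $z\in(0,3/4)$ with $\Phi'(z)=1$. Fix this $z$, and define
\[
p_P=t^{g(P)}z^{|P|-2},\qquad p_0=1-\sum_Pp_P .
\]
Then
\begin{equation}\label{eq:crit}
\sum_P(|P|-1)p_P=1,\qquad\sum_P(|P|-2)p_P=p_0\in(0,1),\qquad\sum_Pe^{\theta|P|}p_P<\infty
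\end{equation}
for some $\theta>0$.

A \textbf{cell} is a $d$-simplex with ordered vertices. For each rooted prime, fix an ordering of its non-root facets and of the vertices of each of them. We \textbf{fill} a cell as follows. With probability $p_0$ we keep it as a facet. With probability $p_P$ we identify it with the root of a new copy of $P$ and replace it by the non-root facets of $P$. These are new cells, which we fill independently by the same rule.

By \eqref{eq:crit} this is a critical branching process, so it ends almost surely. The facets obtained from a cell $c$ form the \textbf{filling} of $c$. Unless the initial cell is kept, adding it back as a root facet turns its filling into a rooted sphere.

By Lemmas~\ref{lem:decomp} and~\ref{lem:closed}, each rooted $T\in\cS$ arises from exactly one set of choices. By additivity, its probability is
\begin{equation}\label{eq:boltz}
t^{g(T)}z^{|T|-2}p_0^{|T|-1}.
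\end{equation}
Conditioning the filling to have $n:=N-1$ facets thus produces $T_N$.

\subsection{Bubbles}

We now group the primes so as to obtain a tree with one node per facet. This is a standard device for trees counted by their leaves \cite{Min05,Riz15}. Start from a cell. Whenever it is replaced by a prime, move to the first of the new cells, and continue until a cell is kept. Let $P_1,\dots,P_K$ be the primes used, where $K\ge0$ is geometric.

The \textbf{bubble} of the cell is $P_1\#\cdots\#P_K$, or the cell itself if $K=0$. It has one kept facet, and
\[
\xi=\sum_{i=1}^K(|P_i|-2)
\]
cells that are still to be filled. We call these its \textbf{children} and repeat the construction in each of them.

The result is a Galton-Watson tree $\tr$ with offspring law $\xi$, decorated by i.i.d.\ bubbles. A node $v$ has a cell $c_v$, a bubble $B_v$ and a kept facet $f_v$. The map $v\mapsto f_v$ is a bijection onto the non-root facets. We write $o$ for the root of $\tr$, $|v|$ for the height of $v$, and $d_\tr$ for the tree distance. Let $\tr_n$ be $\tr$ conditioned to have $n$ nodes.

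By \eqref{eq:crit}, $\E\xi=1$ and $\xi$ has an exponential moment. Let $\varsigma^2>0$ be its variance. By \eqref{eq:DS}, $\xi$ is a multiple of $d-2$. It takes the values $0$, $d$ and $3d-2$; the last comes from the polytopal prime $\partial\Delta^{d-1}*\partial\Delta^2$. Its span is therefore exactly $d-2$. For i.i.d.\ copies $\xi_i$ of $\xi$, the Otter-Dwass formula and the local limit theorem give
\begin{equation}\label{eq:size}
\P(\#\tr=n)=\frac1n\P(\xi_1+\dots+\xi_n=n-1)\sim\frac{d-2}{\varsigma\sqrt{2\pi}}\,n^{-3/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
By \eqref{eq:DS} and \eqref{eq:boltz},
\[
Z_N=\frac{e^{\kappa(D+(N-2)/d)}}{D!\,N}\,z^{-(N-2)}p_0^{-(N-1)}\,\P(\#\tr=N-1).
\]
Now apply \eqref{eq:size}. We get $\mu=\kappa/d-\log(zp_0)$.
\end{proof}

The following theorem of Aldous holds for every critical offspring law of finite variance $\varsigma^2>0$, along those $n$ for which $\tr_n$ is defined.

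\begin{theorem}[\cite{Ald93}; see also \cite{HM12}]\label{thm:aldous}
The tree $\tr_n$, with distance $\varsigma d_\tr/(2\sqrt n)$ and the uniform measure on its nodes, converges in law to the CRT for the GHP distance.
\end{theorem}

We need one more estimate. Let $R_v$ be the number of facets in the filling of $c_v$ that contain a vertex of $c_v$, and put
\[
W_v=1+\sum_{w\text{ child of }v}R_w,\qquad W^*=\max_vW_v.
\]

\begin{lemma}\label{lem:W}
In $\tr$, the variables $R_o$ and $W_o$ have exponential moments. There is $C'$ such that in $\tr_n$ we have $W^*\le C'\log n$ with probability tending to $1$.
\end{lemma}

\begin{proof}
Fix a vertex $a$ of the initial cell. In the filling procedure, follow all the cells that contain $a$. The weight $p_P$ is unchanged when the root of $P$ is reordered. So the number of new cells containing $a$ has the same law whatever the position of $a$ in the current cell. These cells therefore form a Galton-Watson process.

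Some non-root facet of $P$ avoids $a$, so the mean offspring is at most $\sum_P(|P|-2)p_P=p_0<1$. The offspring law has an exponential moment, and hence so does the total progeny. Summing over the $D$ choices of $a$ proves the claim for $R_o$.

The variable $W_o-1$ is a sum of $\xi$ independent copies of $R_o$, so it too has an exponential moment. Each generation of $\tr$ has expected size one, and $W_v$ depends only on the subtree of $v$. Thus
\[
\P\big(\exists v:\ |v|\le n,\ W_v>C'\log n\big)\le(n+1)\,\P(W_o>C'\log n).
\]
For large $C'$ this is $o(n^{-3/2})$, and we conclude by \eqref{eq:size}.
\end{proof}

\section{Triangulation converges to bubble tree}\label{sec:metric}

\subsection{Pinch cells}

We treat the two metrics together. Fix $j\in\{0,d-1\}$. Let $\Gamma$ be the graph whose vertices are the $j$-dimensional faces of the sphere, two of them being adjacent when they lie in a common facet. Let $S(c)$ be the set of $j$-dimensional faces of a cell or bubble $c$. For $j=0$, the metric of $\Gamma$ is $d^\circ$. For $j=d-1$ and distinct facets $f,f'$, we have $d^*(f,f')=1+d_\Gamma(S(f),S(f'))$. For nodes $v,w$, put
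\[
\delta(v,w)=d_\Gamma(S(c_v),S(c_w)).
\]

A face that lies both in the filling of $c_v$ and in a facet outside it is a face of $c_v$. So a path of $\Gamma$ can enter or leave the filling only through $S(c_v)$. The cells $c_v$ thus take the place of the pinch points of \cite{Fen23}.

\begin{lemma}\label{lem:diam}
For every node $v$, the $\Gamma$-diameter of $S(c_v)$ is at most $R_v$, and that of $S(B_v)$ is at most $W_v$. Both bounds are achieved by paths in the filling of $c_v$.
\end{lemma}

\begin{proof}
Both claims are clear if $c_v$ is kept, so suppose it is not. For $j=0$, the vertices of $c_v$ are pairwise adjacent in its filling. For $j=d-1$, two ridges of $c_v$ meet in a $(d-2)$-dimensional face. The facets of the filling around that face form a chain from one ridge to the other. Each of them is counted by $R_v$. This proves the first claim.

The dual graph of the sphere $B_v$ stays connected when $c_v$ is deleted, and every element of $S(B_v)$ lies in a facet of $B_v$ other than $c_v$. So two elements of $S(B_v)$ are joined by a chain of distinct facets of $B_v$, each of which is $f_v$ or the cell of a child $w$. Crossing $f_v$ costs at most $1$, and crossing $c_w$ costs at most $R_w$.
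\end{proof}

Let $o=v_0,v_1,\dots,v_h$ be an ancestral line. Its $i$-th \textbf{slice} consists of the bubble of $v_{i-1}$, the marked child $v_i$, and the fillings of all other children. Let $W_i^-=W_{v_{i-1}}-R_{v_i}$, which is a function of this slice.

\begin{lemma}[Decomposition of paths]\label{lem:paths}
Let $0\le i\le k\le l\le h$.
\begin{enumerate}
\item $\delta(v_i,v_l)$ depends only on slices $i+1,\dots,l$.
\item $\delta(v_i,v_l)\le W^-_{i+1}+\dots+W^-_l$.
\item $0\le\delta(v_i,v_l)-\delta(v_i,v_k)-\delta(v_k,v_l)\le W^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
A shortest path from $S(c_{v_i})$ to $S(c_{v_l})$ meets these sets only at its ends. It therefore uses no facet outside the filling of $c_{v_i}$ and none inside the filling of $c_{v_l}$. This proves part 1.

For part 2, let $i<l$, and take a simple dual path from $c_{v_i}$ to $c_{v_l}$ in the connected sum of the bubbles of $v_i,\dots,v_{l-1}$. Each intermediate facet is a kept facet or an unmarked child. Cross them as in Lemma~\ref{lem:diam}.

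For part 3, every path from $S(c_{v_i})$ to $S(c_{v_l})$ meets $S(c_{v_k})$. This set has diameter at most $W^*$.
\end{proof}

Since $\E\xi=1$, the usual size-biasing identity applies. For every nonnegative function $G$,
\begin{equation}\label{eq:spine}
\E\sum_{v\in\tr,\ |v|=h}G(\text{slices from $o$ to $v$})=\E\,G(\hat A_1,\dots,\hat A_h).
\end{equation}
Here the $\hat A_i$ are i.i.d.\ slices. Each has a bubble biased by its number of children, a uniformly marked child, and independent fillings of the other children. Write $\hat\delta(i,l)$ and $\hat W_i$ for the quantities $\delta(v_i,v_l)$ and $W_i^-$ computed from these slices. The size-biased version of $\xi$ has an exponential moment, so by Lemma~\ref{lem:W} the same is true of $\hat W_1$.

\begin{proposition}\label{prop:a}
Let $m(b)=\E\hat\delta(0,b)$. Then $m(b)/b$ converges to a constant $\mathfrak a_j\in(0,\infty)$ as $b\to\infty$.
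\end{proposition}

\begin{proof}
By Lemma~\ref{lem:paths}, $m$ is superadditive and $m(b)\le b\,\E\hat W_1$. So $m(b)/b$ converges to its supremum, which is finite.

It remains to show that $m(D)>0$. Fix a vertex $a$ of a cell, and suppose its bubble consists of two copies of $\partial\Delta^{d+1}$. The first copy has a facet avoiding $a$. Either this facet is a child, or the second copy is inserted in it. In both cases some child avoids $a$. So at each step, the marked child avoids any prescribed vertex with positive probability. A vertex that has been dropped never returns. Hence, with positive probability, the cell reached after $D$ steps is disjoint from the initial cell, and then $\hat\delta(0,D)\ge1$.
\end{proof}

\subsection{GHP convergence}

We first make the law of large numbers uniform over the conditioned tree.

\begin{proposition}\label{prop:uniform}
As $n\to\infty$, in probability,
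\[
\frac1{\sqrt n}\max_{v,v'\in\tr_n}\big|\delta(v,v')-\mathfrak a_jd_\tr(v,v')\big|\to0.
\]
\end{proposition}

\begin{proof}
Fix $M>0$ and let $b=\lceil n^{1/4}\rceil$. For a node $v$ with ancestral line $(v_i)$, let $q=\lfloor|v|/b\rfloor$ and
\[
X(v)=\sum_{i=0}^{q-1}\delta(v_{ib},v_{(i+1)b}).
\]
Under the law on the right side of \eqref{eq:spine}, the summands are i.i.d.\ with mean $m(b)$. By Lemma~\ref{lem:paths} and Jensen's inequality,
\[
\E e^{\theta\hat\delta(0,b)/b}\le\E e^{\theta\hat W_1}<\infty
\]
for some $\theta>0$ and all $b$. If $|v|\le M\sqrt n$, then $q\le Mn^{1/4}$. Bernstein's inequality and \eqref{eq:spine} give, in the unconditioned tree,
\[
\P\Big(\exists v:\ |v|\le M\sqrt n,\ |X(v)-qm(b)|>bn^{1/5}\Big)\le2(M\sqrt n+1)\,e^{-cn^{3/20}},
\]
with $c=c(M)>0$. By \eqref{eq:size}, this event also has probability tending to $0$ for $\tr_n$.

Lemmas~\ref{lem:diam} and~\ref{lem:paths} show that
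\[
X(v)\le\delta(o,v)\le X(v)+(q+b)W^*.
\]
In $\tr_n$, the error $(q+b)W^*$ is $O(n^{1/4}\log n)$ with probability tending to $1$, by Lemma~\ref{lem:W}. Also $bn^{1/5}=o(\sqrt n)$, and Proposition~\ref{prop:a} gives $qm(b)=\mathfrak a_j|v|+o(\sqrt n)$ uniformly for $|v|\le M\sqrt n$. By Theorem~\ref{thm:aldous}, the height of $\tr_n$ divided by $\sqrt n$ is tight. As $M$ is arbitrary,
\begin{equation}\label{eq:root}
\frac1{\sqrt n}\max_{v\in\tr_n}\big|\delta(o,v)-\mathfrak a_j|v|\big|\to0\quad\text{in probability.}
\end{equation}

Now let $w$ be the last common ancestor of $v$ and $v'$. Every path from $S(c_v)$ to $S(c_{v'})$ meets $S(B_w)$. This set contains $S(c_w)$ and has diameter at most $W^*$. So $\delta(v,v')$ is within $2W^*$ of $\delta(w,v)+\delta(w,v')$. With part 3 of Lemma~\ref{lem:paths}, we get
\[
\big|\delta(v,v')-\delta(o,v)-\delta(o,v')+2\delta(o,w)\big|\le4W^*.
\]
Since $d_\tr(v,v')=|v|+|v'|-2|w|$, the proposition follows from \eqref{eq:root} and Lemma~\ref{lem:W}.
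\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
Two compact metric probability spaces are at GHP distance $O(\varepsilon)$ if there is a correspondence between them of distortion at most $\varepsilon$ to which some coupling of the measures gives mass at least $1-\varepsilon$; see \cite[Proposition 6]{Mie09}.

For the dual metric, match each node $v$ with $f_v$, and match $o$ also with the root facet. For the vertex metric, match each node with all vertices of the facets just assigned to it. In both cases the measures can be coupled so that the correspondence has mass at least $1-1/N$.

The sets $S(f_v)$ and $S(c_v)$ both lie in $S(B_v)$. By Lemma~\ref{lem:diam}, the distance between points matched with $v$ and $v'$ is within $2W^*+1$ of $\delta(v,v')$, computed with the appropriate $j$. Set
\[
a^*=\frac{\varsigma}{2\mathfrak a_{d-1}},\qquad a^\circ=\frac{\varsigma}{2\mathfrak a_0}.
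\]
By Proposition~\ref{prop:uniform} and Lemma~\ref{lem:W}, the GHP distance from each rescaled space to $(\tr_n,\varsigma d_\tr/(2\sqrt n))$, with its uniform measure, tends to $0$ in probability. Theorem~\ref{thm:aldous} completes the proof.
\end{proof}

\section{Singular vertices}

The variables $W_v$ also control the local geometry.

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
Let $a$ be a vertex of $T_N$, and let $v$ be the node closest to $o$ whose bubble contains $a$. Either $v=o$, or $a\notin c_v$. In both cases, every non-root facet containing $a$ lies in the filling of $c_v$.

Such a facet is either $f_v$, or lies in the filling of $c_w$ for a child $w$ of $v$. That filling shares with $B_v$ only the vertices of $c_w$. So in the second case $a\in c_w$, and the facet is counted by $R_w$. Hence $a$ lies in at most $W_v+1$ facets. Now apply Lemma~\ref{lem:W}, increasing $C'$ if necessary.
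\end{proof}

Every prime factor $P$ of $T_N$ belongs to some bubble $B_v$, and then $|P|-2\le W_v$. So Lemma~\ref{lem:W} also gives the following.

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, the largest prime factor of $T_N$ has $O(\log N)$ facets with probability tending to $1$.
\end{corollary}

\end{document}
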